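\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\ft{\mathfrak t}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\cB{\mathcal B}
\newcommand\eps{\varepsilon}
\newcommand\la{\lambda}
\newcommand\wt{\widetilde}
\newcommand\dv{\operatorname{div}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\title[Periodic singular potentials in higher dimensions]{Schr\"odinger operators with periodic singular potentials in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
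We prove that a real periodic operator $-\dv A\nabla+q$ in the plane has purely absolutely continuous band spectrum for every bounded measurable uniformly elliptic symmetric matrix $A$ and every distribution $q$ for which its form is bounded below and closable. In each dimension $d\ge4$ we construct a real periodic distribution $q$ of relative form bound zero such that $-\Delta+q$ has a compactly supported eigenfunction.
\end{abstract}

\maketitle

\section{Introduction}

Hryniv and Mykytyuk \cite{HM} showed that $-d^2/dt^2+q$ has purely absolutely continuous band spectrum for every real periodic $q\in W^{-1}_{2,unif}(\R)$. We study how far this theorem extends to the operators
\[
 S=-\dv A\nabla+q \quad\text{in } L_2(\R^d).
\]
Here $A$ is a measurable real symmetric matrix function with $A,A^{-1}$ bounded and positive, $q$ is a real distribution, and both are $\Z^d$-periodic. We call $q$ \emph{admissible} if the form
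\[
 \ft(u)=\int A\nabla u\cdot\nabla\bar u+\langle q,|u|^2\rangle,\qquad u\in C_0^\infty(\R^d),
\]
is bounded below and closable; $S$ is then the selfadjoint operator associated with the closure $\bar\ft$. Admissibility holds, in particular, if $q$ has \emph{relative bound zero}, that is, if $|\langle q,|u|^2\rangle|\le\eps\|\nabla u\|^2+C_\eps\|u\|^2$ for every $\eps>0$. For $d=1$ and $A=1$ both conditions describe exactly the periodic potentials of \cite{HM}; see Remark~\ref{rem:1d}.

Most results for $d\ge2$ rest on the complex quasimomenta of Thomas \cite{Th}; see the survey \cite{Ku}. In the plane, Shterenberg \cite{Sh1,Sh2} treated measures of relative bound zero and positive potentials, and Danilov \cite{Da1} treated variable metrics without a change of variables. Shargorodsky and Sobolev \cite{SS} used quasiconformal maps to allow a measurable conformal structure. These results admit magnetic potentials, but they require some smoothness of $\det A$. For $A=gI$, Danilov \cite{Da2} proved absolute continuity when $q$ has relative bound zero and the Fourier coefficients of $g^{\pm1/2}$ are summable with the weight $|n|^{1/2}$. For merely measurable $A$, eigenvalues have been excluded near the bottom of the spectrum \cite{AKS} and, very recently, for generic $A$ \cite{FH}.

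For $d\ge3$ and $A=I$, absolute continuity is known for $q\in L_{d/2,loc}$ \cite{Shen} and for several related classes \cite{Da3,Seo}. Filonov \cite{Fi} found, for each $d\ge3$, a H\"older continuous $A$ for which $S$ has an eigenvalue. With $A=I$ there are compactly supported solutions for potentials in $L_p$, $p<d/2$ \cite{KT}, but this class does not ensure form boundedness. Whether unique continuation holds as soon as the selfadjoint operator is well defined is the question behind \cite{KS}.

We prove two theorems. Theorem~\ref{thm:ac} says that \emph{for $d=2$ the spectrum of $S$ is purely absolutely continuous for every $A$ and every admissible $q$}. Thus nothing is assumed beyond what defines the operator. By Filonov's example this statement is false for every $d\ge3$. Theorem~\ref{thm:ev} says that \emph{for $d\ge4$ it is false even when $A=I$ and $q$ has relative bound zero}. So the theorem of \cite{HM}, read as a statement about potentials of relative bound zero, holds for $d\le2$ and fails for $d\ge4$. We do not settle the case $d=3$, $A=I$. Also, the potential in Theorem~\ref{thm:ev} is a distribution, and we claim nothing about potentials that are functions.

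In Section~\ref{sec:str} we remove the potential by a ground state transformation. In Section~\ref{sec:bloch} we attach an integer vector to real Bloch solutions of fast growth, and in Section~\ref{sec:ac} we deduce absolute continuity. Sections~\ref{sec:blocks} and~\ref{sec:ev} contain the counterexample.

Several tools are borrowed. The representation of $q$ in Section~\ref{sec:str} is of the kind studied in \cite{JMV}. Stream functions, the similarity principle and quasiconformal maps that depend on the solution go back to Bers and Nirenberg (see \cite{AIM}); they were applied to the Landis problem in \cite{KSW,LMNN}. The counterexample uses Faddeev's Green function \cite{Fa}, frequencies that grow towards the boundary of the support as in \cite{Pl,Fi,KT}, and flat wave packets like those in the counterexamples to Carleman inequalities of \cite{BKRS}. Moving a potential onto the nodal set is suggested by \cite{LMNN}.

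\begin{example}
Let $d=2$, let $\mathcal M$ be any periodic measurable set, and put $A=(1+1_{\mathcal M})I$. Take the Kronig--Penney potential $q=\alpha\sum_n\delta(x_1-n)$. Theorem~\ref{thm:ac} shows that $S$ has no eigenvalues. As far as we know, this is new even for $\alpha=0$.
\end{example}

We write $\T^2=\R^2/\Z^2$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. The ball with centre $x$ and radius $r$ is $D(x,r)$, and $W^1_p$ is the Sobolev space. Norms of periodic functions are taken over a cell.

\section{Structure of admissible potentials}\label{sec:str}

In Sections~\ref{sec:str}--\ref{sec:ac} we take $d=2$. Let $\phi\in W^1_2(\T^2)$ be real and put $w=e^{2\phi}$. By Trudinger's inequality, $e^{|\phi|}$ belongs to every $L_m(\T^2)$, $m<\infty$, with a bound depending only on $m$ and $\|\phi\|_{W^1_2}$. The same inequality on discs shows that $w$ is a Muckenhoupt $A_2$ weight. Let $\cH$ and $\cH_{per}$ be the spaces of functions on $\R^2$ and $\T^2$ with $\int w(|\nabla v|^2+|v|^2)<\infty$. Test functions are dense in both \cite{Ki}. H\"older's inequality gives $\cH_{per}\subset W^1_r(\T^2)$ for all $r<2$, so $\cH_{per}$ is compactly embedded in $L_2(\T^2,w)$.

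\begin{theorem}\label{thm:str}
If $q$ is admissible, then there are $\la_0\in\R$ and a real $\phi\in W^1_2(\T^2)$ such that $\bar\ft$ has the domain $e^\phi\cH$ and
\begin{equation}\label{eq:gs}
 \bar\ft(e^\phi v)=\int w\,(A\nabla v\cdot\nabla\bar v+\la_0|v|^2),\qquad v\in\cH .
\end{equation}
\end{theorem}

\begin{proof}
Let $\ft_0$ be the form given by the same expression as $\ft$ on $C^\infty(\T^2)$, and let $\la_0$ be its greatest lower bound. Testing $\ft$ on $\psi(x/n)u(x)$ with $\psi\in C_0^\infty$ and $n\to\infty$ shows that $\la_0$ is finite.

Mollify $A$ and $q$ with a nonnegative kernel. The new form is an average of translates of $\ft_0$ and converges to $\ft_0$ on each smooth function. Hence its lowest eigenvalue $\la_\eps$ tends to $\la_0$. Write its ground state as $e^{\phi_\eps}$, with $\phi_\eps$ of mean zero. Then
\[
 q_\eps-\la_\eps=\dv A_\eps\nabla\phi_\eps+A_\eps\nabla\phi_\eps\cdot\nabla\phi_\eps .
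\]
Integration over $\T^2$ shows that $\phi_\eps$ is bounded in $W^1_2$. Let $\phi$ be a weak limit point. Since $A_\eps\to A$ boundedly almost everywhere, weak lower semicontinuity gives
\begin{equation}\label{eq:ric}
 q-\la_0=\dv A\nabla\phi+A\nabla\phi\cdot\nabla\phi+\mu
\end{equation}
with a periodic measure $\mu\ge0$. Thus for a test function $u=e^\phi v$
\begin{equation}\label{eq:gs0}
 \ft(u)-\la_0\|u\|^2=\int wA\nabla v\cdot\nabla\bar v+\int|u|^2\,d\mu ,
\end{equation}
and the same holds for $\ft_0$.

Take a normalised minimising sequence $u_n$ for $\ft_0$. By \eqref{eq:gs0} and the compact embedding, $\int|u_n|^2d\mu\to0$, and a subsequence of $e^{-\phi}u_n$ tends in $\cH_{per}$ to a constant $c\ne0$. For $v\in C_0^\infty(\R^2)$ the functions $vu_n/c$ tend to $e^\phi v$ in $L_2$ and form a Cauchy sequence for $\ft$. So \eqref{eq:gs} holds for such $v$, and by density for all $v\in\cH$. Finally, $e^\phi\cH$ is complete in the form norm and contains $C_0^\infty$, so it is the whole domain.
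\end{proof}

\begin{remark}\label{rem:1d}
The proof of \eqref{eq:ric} works in any dimension. For $d=1$ it shows that an admissible $q$ lies in $W^{-1}_{2,unif}(\R)$. Such potentials have relative bound zero by \cite{HM}.
\end{remark}

\section{Real Bloch solutions}\label{sec:bloch}

We first treat isotropic equations. The constants must not depend on the coefficients, because later the coefficients will depend on the solution.

Let $\Gamma=\Lambda\Z^2$ be a lattice and $\Gamma^*=2\pi(\Lambda^T)^{-1}\Z^2$. Let $\phi$ and $J$ be real $\Gamma$-periodic functions such that, for some $K$ and $p_0\in(1,2)$,
\begin{equation}\label{eq:K}
 \|\Lambda^{\pm1}\|\le K,\qquad \|\phi\|_{W^1_2}\le K,\qquad \|J\|_{L_{p_0}}\le K .
\end{equation}
Put $w=e^{2\phi}$. Consider a real solution $v\not\equiv0$ of
\begin{equation}\label{eq:iso}
 \dv w\nabla v+Jwv=0
\end{equation}
such that $w(|\nabla v|^2+v^2)\in L_{1,loc}$ and $e^{-\eta\cdot x}v$ is $\Gamma$-periodic for some $\eta\in\R^2\setminus\{0\}$. With $X=e^{-\eta\cdot x}w\nabla v$ define
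\begin{equation}\label{eq:F}
\begin{gathered}
 v^*=e^{\eta\cdot x}(|\eta|^2-\Delta)^{-1}\bigl((\eta_2-\partial_2)X_1-(\eta_1-\partial_1)X_2\bigr),\\
 F=e^\phi v+ie^{-\phi}v^* .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:rep}
There is $C=C(K,p_0)$ such that for $|\eta|\ge C$
\[
 F=\exp\bigl((\eta+i\xi)\cdot x+\Sigma\bigr),
\]
where $\xi\in\Gamma^*$, $\bigl||\xi|-|\eta|\bigr|\le C$, and $\Sigma$ is $\Gamma$-periodic with $\|\nabla\Sigma\|_{L_2}\le C$.
\end{lemma}

\begin{proof}
Put $h=-(\eta+\nabla)\cdot X=Jwe^{-\eta\cdot x}v$ and $b=(\eta-\nabla)(|\eta|^2-\Delta)^{-1}h$. A direct computation gives
\[
 (\partial_2v^*,-\partial_1v^*)=w\nabla v+e^{\eta\cdot x}b .
\]
Identify vectors in $\R^2$ with complex numbers and let $\bar\partial=\frac12(\partial_1+i\partial_2)$. The last identity yields
\begin{equation}\label{eq:dbar}
 \bar\partial F=(\bar\partial\phi)\bar F-\tfrac12e^{\eta\cdot x-\phi}b .
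\end{equation}

Fix $p_1\in(1,p_0)$. The kernel of the map $h\mapsto b$ is bounded by $C|x|^{-1}e^{-|\eta||x|/2}$, so its $L_s$-norm is $O(|\eta|^{1-2/s})$ for $1\le s<2$. Take $s$ close to $2$. Young's inequality gives $r_1>2$ and $\gamma>0$ with
\begin{equation}\label{eq:b}
 \|b\|_{L_{r_1}}\le C|\eta|^{-\gamma}\|h\|_{L_{p_1}} .
\end{equation}
The right side is finite. Moreover, $F$ lies locally in $W^1_p$ for all $p<2$ and in $L_m$ for all $m<\infty$, which justifies the product rule below.

Let $a=(\bar\partial\phi)\bar F/F$, with $a=0$ where $F=0$. This function is periodic and $\|a\|_{L_2}\le C$. Write $a=a_0+\bar\partial g$, where $a_0$ is the mean of $a$ and $g$ is periodic with $\|g\|_{W^1_2}\le C$. Choose $\xi\in\Gamma^*$ to minimise the modulus of $c=\frac12(\eta+i\xi)-a_0$. Then $|c|\le C$, whence $\bigl||\xi|-|\eta|\bigr|\le C$. Minimality also gives $|c+i\xi'/2|\ge|\xi'|/4$ for all $\xi'\in\Gamma^*$.

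By \eqref{eq:dbar}, the periodic function $Y=e^{-g-(\eta+i\xi)\cdot x}F$ satisfies
\[
 \bar\partial Y+cY=R:=-\tfrac12e^{-g-\phi-i\xi\cdot x}b .
\]
Let $Y_0$ be the mean of $Y$ and fix $r\in(2,r_1)$. Fourier series give $\|Y-Y_0\|_{W^1_2}\le C\|R\|_{L_2}$. The Calder\'on--Zygmund inequality then gives $\|Y-Y_0\|_{W^1_r}\le C\|R\|_{L_r}$, so $Y$ is bounded. Now $|h|\le|J|e^{\phi+|g|}|Y|$. From \eqref{eq:b} and the inequalities of H\"older and Trudinger we obtain
\[
 \|Y-Y_0\|_{L_\infty}+\|Y-Y_0\|_{W^1_r}\le C|\eta|^{-\gamma}\|Y\|_{L_\infty}.
\]
As $Y\not\equiv0$, for large $|\eta|$ we get $Y_0\ne0$ and $Y=Y_0(1+Z)$ with $|Z|\le\frac12$ and $\|Z\|_{W^1_r}\le1$. Take $\Sigma=g+\log Y_0+\log(1+Z)$.
\end{proof}

We return to the $\Z^2$-periodic coefficients $A$ and $w$ of Theorem~\ref{thm:str}.

\begin{lemma}\label{lem:nofam}
For each $\la\in\R$ there is an interval $[t_0,t_1]$ on which there is no real-analytic family of real nonzero $p_t\in\cH_{per}$ such that $v_t=e^{tx_1}p_t$ solves $\dv wA\nabla v_t+\la wv_t=0$.
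\end{lemma}

\begin{proof}
Suppose such a family is given on an interval with $t_0$ large. The constants $C$, $K$, $p_0$ below depend only on $A$, $\phi$ and $\la$.

\emph{Step 1: isothermal coordinates.} The periodic field $e^{-tx_1}\nabla v_t$ is analytic in $t$ with values in $L_1(\T^2)$. A power series that converges absolutely in $L_1$ converges absolutely almost everywhere. So we may assume that this field is analytic in $t$ for almost every $x$. The line $\Theta_t(x)$ that it spans extends continuously in $t$ across isolated zeros. If the field vanishes at $x$ for all $t$, let $\Theta_t(x)$ be the first coordinate axis.

Let $A_t(x)$ be the symmetric matrix of determinant $1$ that agrees with $A(x)$ on $\Theta_t(x)$. If the first column of $A$ is $(\alpha,\beta)$ in an orthonormal basis starting along $\Theta_t$, then in this basis
\[
 A_t=\begin{pmatrix}\alpha&\beta\\ \beta&(1+\beta^2)/\alpha\end{pmatrix}.
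\]
Thus $A_t$ is periodic, elliptic uniformly in $t$, and continuous in $t$ for almost every $x$. By construction, $A_t\nabla v_t=A\nabla v_t$.

We use the following facts about the Beltrami equation \cite[Ch.~3, 5]{AIM}. There is a unique quasiconformal homeomorphism $f_t$ of the plane that fixes $0$ and $1$ and satisfies $Df_t\,A_t\,Df_t^T=(\det Df_t)I$. It depends continuously on $t$ in the locally uniform topology. Normalised maps of bounded distortion form a compact family. Their Jacobians, and those of their inverses, are locally uniformly bounded in some $L_{p_0}$ with $p_0>1$.

By uniqueness, $f_t$ conjugates each nonzero integer translation to a conformal automorphism of the plane without fixed points. Hence $f_t(x+n)=f_t(x)+\Lambda_tn$ for $n\in\Z^2$. The matrix $\Lambda_t$ is invertible because the action is properly discontinuous. It is continuous in $t$, and $\|\Lambda_t^{\pm1}\|\le K$ by compactness.

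Put $\wt v_t=v_t\circ f_t^{-1}$, $\wt\phi_t=\phi\circ f_t^{-1}$ and $J_t=\la\det Df_t^{-1}$. The change of variables turns $\int wA_t\nabla v\cdot\nabla\psi$ into $\int e^{2\wt\phi_t}\nabla\wt v\cdot\nabla\wt\psi$. This holds for smooth $v$ by the chain rule and in general by density. Note also that $\wt\psi\circ f_t\in W^1_{2p_0}$ belongs to $\cH$ when $\wt\psi\in C_0^\infty$. Therefore \eqref{eq:K} and \eqref{eq:iso} hold for $\Lambda_t,\wt\phi_t,J_t,\wt v_t$, with $\eta_t=(\Lambda_t^T)^{-1}(t,0)$. Lemma~\ref{lem:rep} provides $F_t$, $\xi_t$, $\Sigma_t$. The vector $\nu_t=\Lambda_t^T\xi_t$ lies in $2\pi\Z^2$, and
\begin{equation}\label{eq:nu}
 C^{-1}t-C\le|\nu_t|\le Ct+C .
\end{equation}

\emph{Step 2: $\nu_t$ is continuous.} Let $t_j\to t$. The maps $f_{t_j}^{-1}$ converge locally uniformly, and sets of small measure have uniformly small images under $f_{t_j}$. By the theorems of Lusin and Egorov, $\wt\phi_{t_j}\to\wt\phi_t$ and $\wt v_{t_j}\to\wt v_t$ locally in measure. In view of the uniform bounds, $e^{2\wt\phi_{t_j}}$ converges in every $L_{m,loc}$, and $\nabla\wt v_{t_j}$ converges weakly in $L_{p,loc}$ for $p<2$. So the periodic fields $X$ in \eqref{eq:F} converge weakly in $L_{3/2,loc}$. They are convolved in \eqref{eq:F} with kernels that converge in $L_1(\R^2)$. Hence the functions $v^*$ converge in $L_{1,loc}$, and $F_{t_j}\to F_t$ locally in measure.

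Write $F_t/|F_t|=e^{i\theta_t}$ with $\theta_t=\xi_t\cdot x+\Im\Sigma_t$. After subtracting multiples of $2\pi$, the functions $\theta_{t_j}$ are bounded in $W^1_{2,loc}$. For any weak limit point $\theta$, the difference $\theta-\theta_t$ is a $W^1_{2,loc}$-function with values in $2\pi\Z$, hence a constant. Passing to the limit in
\[
 \theta_{t_j}(x+\Lambda_{t_j}n)-\theta_{t_j}(x)=\nu_{t_j}\cdot n ,\qquad n\in\Z^2,
\]
we get $\nu_{t_j}\to\nu_t$.

Thus $\nu_t$ is constant on $[t_0,t_1]$. This contradicts \eqref{eq:nu} if $t_1/t_0$ is large enough.
\end{proof}

\section{Absolute continuity in the plane}\label{sec:ac}

By Theorem~\ref{thm:str} and the Floquet transform, $S-\la_0$ is unitarily equivalent to the direct integral over $k\in[0,2\pi)^2$ of the operators $T(k)$ in $L_2(\T^2,w)$ given by the forms
\[
 \int_{\T^2}wA(\nabla+ik)p\cdot(\nabla-ik)\bar p,\qquad p\in\cH_{per}.
\]
For $k\in\mathbb C^2$ these form an analytic family of type (B) with compact resolvents. Along any real line the eigenvalues and an orthonormal basis of eigenvectors can be chosen analytic \cite[Theorem~VII.3.9 and Remark~VII.4.22]{Ka}.

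\begin{lemma}\label{lem:noflat}
No $\la\in\R$ is an eigenvalue of $T(k_1,0)$ for all real $k_1$.
\end{lemma}

\begin{proof}
Suppose that $\la$ is such a number. Let $\mathcal T(t):\cH_{per}\to\cH_{per}^*$ be the operator of the form of $T(-it,0)-\la$. It is Fredholm of index zero, polynomial in $t$, and real for real $t$. Its kernel consists of those $p$ for which $e^{tx_1}p$ solves the equation of Lemma~\ref{lem:nofam}. By the analytic Fredholm theorem this kernel is nontrivial for every $t$.

Let $m$ be its least dimension for real $t$, attained at $t_*$. Choose a real operator $Q$ of rank $m$ such that $\mathcal T(t_*)+Q$ is invertible, and a real $y\ne0$ in the range of $Q$. For real $t$ near $t_*$, the kernel of $\mathcal T(t)$ lies in the $m$-dimensional space $(\mathcal T(t)+Q)^{-1}\operatorname{ran}Q$ and so equals it. Therefore the meromorphic function $p_t=(\mathcal T(t)+Q)^{-1}y$ satisfies $\mathcal T(t)p_t=0$ identically. It has no zeros and is real for real $t$. Multiply it by the real polynomial that exactly cancels its poles in $[t_0,t_1]$. The result contradicts Lemma~\ref{lem:nofam}.
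\end{proof}

\begin{theorem}\label{thm:ac}
Let $d=2$, let $A$ be a real symmetric, bounded, measurable, uniformly elliptic periodic matrix function, and let $q$ be an admissible periodic distribution. Then $S$ has purely absolutely continuous spectrum, which is a locally finite union of nondegenerate closed intervals.
\end{theorem}

\begin{proof}
Let $\mu_j(k_2)$ be the analytic eigenvalue branches of $T(0,k_2)$. Suppose that for uncountably many $k_2$ the family $k_1\mapsto T(k_1,k_2)$ has a constant branch. Then one $j$ has the following property: for uncountably many $k_2$, the number $\mu_j(k_2)$ is an eigenvalue of $T(k_1,k_2)$ for all real $k_1$. For each fixed $k_1$, the analytic Fredholm theorem extends this to all real $k_2$. The case $k_2=0$ contradicts Lemma~\ref{lem:noflat}.

So for almost every $k_2$ all branches in $k_1$ are analytic and nonconstant, and $\int^\oplus T(k_1,k_2)\,dk_1$ is purely absolutely continuous. The same then holds for the integral over $k_2$, that is, for $S$. The spectrum of $S-\la_0$ is the union of the ranges of the ordered eigenvalues of $T(k)$. These are continuous in $k$ and tend to infinity uniformly with their index. None is constant, since $S$ has no eigenvalues.
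\end{proof}

\section{Building blocks in dimensions $d\ge4$}\label{sec:blocks}

From now on $d\ge4$ and $A=I$. The eigenfunction will be a sum of localised blocks. Each block is harmonic, up to a negligible error, outside a short row of poles. Each pole is hidden inside a flat wave packet, and only there is a large potential needed. In this section $N$ is a large parameter, $o(1)$ refers to $N\to\infty$, and $C$ depends only on $d$.

Write $x=(t,y)$ with $y\in\R^{d-1}$, and put $r=|y|$, $e_0=(1,0)$ and
\[
 \cL=-e^t\Delta e^{-t}=-\Delta+2\partial_t-1 .
\]
Let $\mathcal J(y)=\int_{S^{d-2}}e^{i\vartheta\cdot y}d\vartheta$ and $c_d=\frac12(2\pi)^{1-d}$. The fundamental solution of $-\Delta$ is $\cN=c_d\int_0^\infty e^{-\la|t|}\la^{d-3}\mathcal J(\la y)\,d\la$. Faddeev's function
\[
 G=e^t\Bigl(\cN-c_d\int_0^1e^{-\la t}\la^{d-3}\mathcal J(\la y)\,d\la\Bigr)
\]
is real and satisfies $\cL G=\delta$. We need two formulas for it.

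First substitute $\la=1+\mu$. For $t>0$ we integrate over $\mu>0$. For $t<0$ we extend the range $-1<\mu<0$ to $\mu<0$, at the cost of $O(e^{-|t|})$. In both cases
\begin{equation}\label{eq:G1}
 G=c_d\int_{S^{d-2}}e^{i\vartheta\cdot y}\,(1-\partial_\zeta)^{d-3}\frac1\zeta\Big|_{\zeta=t-i\vartheta\cdot y}d\vartheta+O(e^{-|t|}),\qquad|t|\ge1 .
\end{equation}

Next, with $\nu=(d-3)/2$ and the Hankel function $H^{(1)}_\nu$, put
\[
 b(\la,r)=\frac{i\,r^{d/2-1}}{4\pi}\Bigl(\frac{\la}{2\pi r}\Bigr)^\nu e^{-i\la r}H^{(1)}_\nu(\la r).
\]
Then $c_d\la^{d-3}\mathcal J(\la y)=r^{1-d/2}\Im(e^{i\la r}b)$ for $\la>0$. By the standard Hankel asymptotics, for $r\ge1$ the function $b$ is holomorphic in $-\pi/2<\arg\la<\pi$ with $|b|\le C(1+|\la|)^d$, and $b(1,r)\to b_\infty\ne0$ as $r\to\infty$. For $t>0$ rotate the ray $\la>1$ to $\la=1+i\kappa$. This gives
\begin{equation}\label{eq:G2}
 G=r^{1-d/2}\Re\,e^{ir}\int_0^\infty e^{-\kappa(r+it)}b(1+i\kappa,r)\,d\kappa,\qquad r\ge1 .
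\end{equation}
Both sides are analytic in $t$, so \eqref{eq:G2} holds for all $t$.

For an integer $M\ge0$ and $L\ge1$ put $\mathcal Df(x)=\sum_{k=0}^M(-1)^k\binom Mkf(x-kLe_0)$. If $r\ge1$ and $|x|\ge C(M+1)^2L$, then with $\zeta=r+it$
\begin{equation}\label{eq:G3}
 \mathcal DG=\frac{M!\,L^M}{r^{d/2-1}}\Bigl\{\Re\frac{(-i)^Mb(1,r)e^{ir}}{\zeta^{M+1}}+O\Bigl(\frac{(M+1)^2L}{|x|^{M+2}}\Bigr)\Bigr\}.
\end{equation}
Indeed, $\mathcal D$ inserts the factor $(1-e^{i\kappa L})^M$ into \eqref{eq:G2}. Rotate to $\kappa=\sigma/\zeta$ with $\sigma>0$, which keeps $\Im(1+i\kappa)>0$. Then
\[
 (1-e^{i\kappa L})^Mb(1+i\kappa,r)=(-i\kappa L)^M\bigl(b(1,r)+O(e^{C(M+1)L|\kappa|}-1)\bigr),
\]
and integration against $e^{-\sigma}d\sigma/\zeta$ gives \eqref{eq:G3}.

Now set
\[
 M=\lceil N^{20}\rceil,\qquad \rho=N^{25},\qquad L=N^{20d},
\]
\[
 X=\Bigl(\frac tN,\frac{y_1}N,\frac{y_2}N,\frac{y_3}{\sqrt N},\dots,\frac{y_{d-1}}{\sqrt N}\Bigr),\qquad a(x)=e^{-\langle X\rangle}.
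\]
Fix a smooth $\chi_0$ that vanishes near $0$ and equals $1$ for $|x|\ge1$. Define
\[
 P=\chi_0G+Na\,(\cos y_1+\cos y_2),\qquad B=\mathcal DP .
\]
We call $B$ a \emph{block}. Since $\partial_ta$, $\partial_{y_1}a$, $\partial_{y_2}a$ and $\Delta a$ are $O(a/N)$, we have
\begin{equation}\label{eq:LP}
 |\cL P|\le Ca\le Ce^{-|x|/N}.
\end{equation}

\begin{lemma}\label{lem:block}
For large $N$ the following hold.
\begin{enumerate}
\item[(i)] If $|x|\le3\rho$ and $0\le k\le M$, then
\[
 B(x+kLe_0)=(-1)^k\binom Mk\bigl(P(x)+o(\rho^{-d/2})\bigr).
\]
\item[(ii)] If $|x|\ge e^{N/3}$, then $|B|+|\nabla B|\le M!\,L^M(C/|x|)^M$.
\item[(iii)] If $x_0=(t_0,y_0)$ and $|y_0|\ge e^{N/3}$, then for some $\theta\in\R$ and all $x\in D(x_0,2)$
\[
 B(x)=|b_\infty|\,M!\,L^M|y_0|^{1-d/2}|x_0|^{-M-1}\bigl(\cos(r+\theta)+o(1)\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use the identity
\[
 \Pi(\zeta):=\sum_{j=0}^M\frac{(-1)^j\binom Mj}{\zeta-jL}=\frac{(-1)^MM!\,L^M}{\prod_{j=0}^M(\zeta-jL)} .
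\]
On the circle $|\zeta-kL|=L/2$ it gives
\[
 |\Pi|\le\frac2L\binom Mk\prod_{j\ne k}\Bigl(1-\frac1{2|j-k|}\Bigr)^{-1}\le\frac{CM}L\binom Mk .
\]
Remove the term $j=k$. By Cauchy's estimates, the rest of the sum and its first $d$ derivatives obey the same bound in $|\zeta-kL|\le L/4$. By \eqref{eq:G1}, the terms $j\ne k$ of $B(x+kLe_0)$ therefore sum to
\[
 O\bigl(\tbinom MkM/L\bigr)+O\bigl(2^MNe^{-L/2N}\bigr).
\]
Since $M/L=o(\rho^{-d/2})$, this proves (i).

For $|x|\ge e^{N/3}$, both $B-\mathcal DG$ and $\cL B$ are $O(2^MNe^{-|x|/2N})$, which is negligible. So (iii) follows from \eqref{eq:G3}. The bound for $|B|$ in (ii) follows from \eqref{eq:G3} if $r\ge1$, and from \eqref{eq:G1} and the product formula for $\Pi$ if $r\le1$. Interior elliptic estimates give the bound for $\nabla B$.
\end{proof}

The local size of $P$ is $m(x)=Na(x)+\langle x\rangle^{-1}\langle y\rangle^{1-d/2}$. Fix $R_0\ge2$ such that the first Dirichlet eigenvalue of the ball of radius $R_0$ in $\R^{d-1}$ is less than $1$. Every nonzero real solution of $\Delta_yF+F=0$ changes sign in that ball.

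\begin{lemma}\label{lem:low}
For every $\eps>0$ there is $c>0$ with the following property for all large $N$ and all $x_0$. Let $\wt P$ be real with $|\wt P-P|\le c\,m(x_0)$ on $D(x_0,R_0)$. Then the set where $|\wt P|\le c\,m(x_0)$ has measure at most $\eps$ in $D(x_0,2)$. Moreover, each of the sets $\{\wt P>0\}$ and $\{\wt P<0\}$ has measure at least $c$ in $D(x_0,R_0)$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $c_j\to0$, $N_j\to\infty$ and centres $x_j=(t_j,y_j)$. We claim that a subsequence of $P(x_j+\cdot)/m(x_j)$ converges locally uniformly to a nonzero solution $F(y)$ of $\Delta_yF+F=0$. Such an $F$ is real-analytic and changes sign in $D(0,R_0)$, so the claim gives a contradiction.

We have $a(x_j+\cdot)/a(x_j)\to1$. So the normalised wave packet tends to a translate $F_1$ of $\cos y_1+\cos y_2$. If $x_j$ stays bounded, then $F=F_1$.

Let $|x_j|\to\infty$. Then a subsequence of $\langle x_j\rangle\langle y_j\rangle^{d/2-1}G(x_j+\cdot)$ has a limit $F_2\ne0$. If $y_j$ stays bounded, $F_2$ is a multiple of a translate of $\mathcal J$, by \eqref{eq:G1}. If $|y_j|\to\infty$, it is a multiple of $\cos(\vartheta\cdot y+\theta)$ with $|\vartheta|=1$, by \eqref{eq:G3} with $M=0$. Thus $F=\alpha F_1+(1-\alpha)F_2$ for some $\alpha\in[0,1]$. The Fourier transform of $F_1$ has four atoms, and that of $F_2$ has at most two. Hence $F\ne0$.
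\end{proof}

The potential needed near a pole has size $a/m$. Taking a weighted geometric mean, we find
\begin{equation}\label{eq:om}
 \frac am\le\min\{N^{-1},\,a\langle x\rangle^{d/2}\}\le C\omega,\qquad \omega(x):=N^{-9/10}\langle X\rangle^{-2d}.
\end{equation}
This majorant satisfies
\begin{equation}\label{eq:omK}
 \int\omega^2\le CN^d,\qquad \cN*\omega^2\le CN^{-3/10}.
\end{equation}
For the second bound, estimate $\langle X\rangle^{-4d}$ by $\langle(t,y_1,y_2)/N\rangle^{-4}\langle y_3/\sqrt N\rangle^{-2}$. Integrating out $y_4,\dots,y_{d-1}$ leaves the kernel $C|x|^{-2}$ in $\R^4$. Drop $y_3$ from this kernel. The first three variables then contribute $CN$, and $y_3$ contributes $C\sqrt N$.

\section{A periodic potential with an eigenvalue}\label{sec:ev}

\begin{theorem}\label{thm:ev}
For every $d\ge4$ there is a real periodic distribution $q$ of relative bound zero such that $-\Delta+q$ has a compactly supported eigenfunction $u\in C^1(\R^d)$, and hence an eigenvalue of infinite multiplicity. One can take $q=V+\dv W$, where $V$ is bounded and $|W|^2$ belongs to the Kato class.
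\end{theorem}

The following lemma removes the error of an approximate solution from the set where that solution is small. Fix $\chi\in C_0^\infty(D(0,2))$ with $\chi=1$ on $D(0,1)$.

\begin{lemma}\label{lem:abs}
Let $\tau$ and $E$ be positive measurable functions on an open set $\Omega\subset\R^d$. Suppose that each ball $D_x=D(x,1/\tau(x))$ has its closure in $\Omega$, and that $\tau/\tau(x)\in[\frac12,2]$ and $E/E(x)\in[K^{-1},K]$ on $D_x$. Let $\cP=-\Delta+V_0$ with $|V_0|\le K\tau^2$. There are $\eps_0>0$ and $C$, depending only on $d$ and $K$, such that the following holds. If
\begin{equation}\label{eq:thin}
 |\cB\cap D_x|\le\eps_0\tau(x)^{-d}\quad\text{for all }x\in\Omega,
\end{equation}
and $|f|\le K\tau^2E$, then there is $v$ with $\cP v=-f$ on $\cB$, $|v|\le CE$ and $|\cP v|\le C\tau^2E$. It is real if $f$ and $V_0$ are real.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the operator with kernel $\cN(x-x')\chi(4\tau(x')(x-x'))$. Then $\cP\mathcal K=I+\mathcal K_1$, where the kernel of $\mathcal K_1$ is bounded by $C\tau(x)^2|x-x'|^{2-d}$ and vanishes for $x'\notin D_x$. Consider functions $h$ that vanish off $\cB$, with the norm $\sup|h|/(\tau^2E)$. By \eqref{eq:thin}, $1_\cB\mathcal K_1$ has norm at most $C\eps_0^{2/d}$ on this space, and we make this at most $\frac12$. Solve $h+1_\cB\mathcal K_1h=-1_\cB f$ and put $v=\mathcal Kh$.
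\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ev}]
\emph{Step 1: the scales.} Let $\delta>0$ be small; it is chosen last. Put $s=\log|x|$, and on the shell $\Omega=\{|s|<\delta\}$ define
\[
 N=\frac1{\delta-|s|},\quad \Phi=\int_0^{|s|}e^{1/(\delta-s')}ds',\quad \tau=\frac{e^N}{|x|},\quad \ell=\frac{N^8}{\sqrt\tau},\quad R=N\ell .
\]
The parameters $M,\rho,L$ are now functions of $x$ through $N$. For $s\ne0$ we have $|\nabla\Phi|=\tau$ and $|\nabla^2\Phi|\le CN^2\tau$. On a ball of radius $10R$ the functions $N,\tau,\ell$ change by a factor $1+o(1)$, and $M$ changes by at most $1$.

\emph{Step 2: an approximate solution.} Let $\sigma=\delta^3$, and let $\ell_0$ be the value of $\ell$ at $s=0$. In $\{\sigma+\ell_0\le|s|<\delta\}$ choose a maximal set of centres $z$ with $|z-z'|\ge\min\{\ell(z),\ell(z')\}$. For each centre take coordinates $x_z=(t_z,y_z)=\tau(z)O_z(x-z)$, with $O_z$ orthogonal and $t_z=\nabla\Phi(z)\cdot(x-z)$. With all parameters evaluated at $z$, put
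\[
 \beta_z=M!\,L^M(\tau\ell)^{-M},\qquad U_z=\beta_z^{-1}e^{-\Phi(z)-t_z}B(x_z)\,\chi\Bigl(\frac{x-z}R\Bigr).
\]
Then $e^{-MN}\le\beta_z\le e^{-MN/3}$. At most $CN^d$ of the supports meet at any point. Since $N^2\tau R^2=N^{20}$, we have $\Phi(z)+t_z=\Phi+O(M)$ on the support of $U_z$. Lemma~\ref{lem:block}(ii) gives
\begin{equation}\label{eq:up}
 |U_z|\le e^{-\Phi}\bigl(C\ell/|x-z|\bigr)^M\quad\text{for }|x-z|\ge\ell/4 .
\end{equation}

We fill the middle of the shell with spherical harmonics. Let $\tau_0=e^{1/\delta}$, $n=\lceil3\tau_0\rceil$ and $\mu=n+d/2-1$. Let $Y_i$ be a real orthonormal basis of spherical harmonics of degree $n$. Since $\sum Y_i^2$ is constant, $C^{-1}\le\max_i|Y_i|$ and $\sum_i|Y_i|\le C\tau_0^d$ everywhere. Let $[s]$ be a smooth convex function equal to $|s|$ for $|s|\ge\sigma/4$, with second derivative $O(1/\sigma)$. Let $\Phi_\sigma$ be the value of $\Phi$ at $|s|=\sigma$. Put
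\[
 \psi(s)=e^{-\Phi_\sigma-\mu([s]-\sigma)},\qquad V_0=|x|^{-2}(\psi''/\psi-\mu^2),\qquad \cP=-\Delta+V_0 .
\]
Then $|V_0|\le C\tau^2$, and $V_0$ vanishes on the supports of all $U_z$. The functions $|x|^{1-d/2}\psi(s)Y_i(x/|x|)$ are annihilated by $\cP$. Multiply them by a smooth cutoff in $s/\sigma$ that equals $1$ for $|s|\le2\sigma$ and $0$ for $|s|\ge3\sigma$, and call the results $\Theta_i$. Since $e^N\le2\tau_0$ for $|s|\le3\sigma$, we have
\begin{equation}\label{eq:psi}
 \psi e^\Phi\ge1\quad(|s|\le\sigma),\qquad \psi e^\Phi\le e^{-\tau_0(|s|-\sigma)}\quad(\sigma\le|s|\le3\sigma).
\end{equation}
With coefficients $\gamma_z,\gamma_i\in[1,2]$, to be chosen in Step~3, set
\[
 U=\sum_z\gamma_zU_z+\sum_i\gamma_i\Theta_i .
\]

For a pole $g=(z,k)$, $0\le k\le M$, put
\[
 x_g=x_z-kLe_0,\qquad Z_g=\{|x_g|\le\rho\},\qquad \kappa_g=\binom Mk\beta_z^{-1}e^{-\Phi(z)-t_z}.
\]
The functions $P,a,m,\omega$ of $x_g$ are taken with $N=N(z)$. The concentric balls $3Z_g$ are disjoint, lie within $o(\ell)$ of their centres $z$, and are contained in $\{|s|\ge\sigma\}$. On the support of $U_z$ we have $e^{MN/4}\le\kappa_ge^\Phi\le e^{2MN}$. By \eqref{eq:up} and \eqref{eq:psi}, the other blocks and the $\Theta_i$ contribute at most $C^Me^{-\Phi}$ to $U$ on $3Z_g$. Lemma~\ref{lem:block}(i) therefore gives
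\begin{equation}\label{eq:near}
 U=(-1)^k\gamma_z\kappa_g\bigl(P(x_g)+o(m(x_g))\bigr)\quad\text{on }3Z_g .
\end{equation}

Define
\[
 E=E_0+\sum_g\kappa_g\,a(x_g)1_{Z_g},\qquad E_0=e^{-\Phi}N^{-N^{20}/2}.
\]
We claim that $|\cP U|\le C\tau^2E$. By Lemma~\ref{lem:block}(ii), cutting off a block causes an error of at most $\tau^2e^{-\Phi}(C/N)^M$. By \eqref{eq:psi}, cutting off the $\Theta_i$ causes an error of at most $\tau^Ce^{-\Phi-\tau_0\sigma}$. By \eqref{eq:LP}, the pole $g$ contributes at most $C\tau^2\kappa_ga(x_g)$. For $|x_g|\ge\rho/2$ we have
\[
 \kappa_ga(x_g)\le e^{-\Phi}e^{2MN-\rho/2N}\le e^{-M}E_0 .
\]
These bounds prove the claim. The last one also shows that $E$ changes by a bounded factor on each ball $D_x$. So $\tau$, $E$, $V_0$ and $f=\cP U$ satisfy the assumptions of Lemma~\ref{lem:abs}, with $K$ depending only on $d$.

\emph{Step 3: $U$ is rarely small.} Let
\[
 \cB_1=\bigcup_g\{x\in Z_g:|U|\le c_1\kappa_gm(x_g)\},\qquad \cB_2=\{|U|\le e^{-\Phi}N^{-N^{20}/4}\}.
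\]
Fix $\eps>0$. By \eqref{eq:near} and Lemma~\ref{lem:low}, we have $|\cB_1\cap D_x|\le C\eps\tau(x)^{-d}$ for a suitable $c_1=c_1(\eps)$ and all small $\delta$.

Let $U_*(x)$ be the largest of the numbers $|U_z(x)|$ and $|\Theta_i(x)|$. For $|s|\le\sigma$, \eqref{eq:psi} gives $U_*\ge C^{-1}e^{-\Phi}$. From a point with $|s|\ge\sigma$, move by $2\ell$ along $\nabla\Phi$ and by $3\ell$ in a perpendicular direction. The new point lies within $(1+o(1))\ell$ of a centre $z$. Hence the original point satisfies $|y_z|\ge\tau\ell$ and $|x_z|\le6\tau\ell$. Lemma~\ref{lem:block}(iii) now shows that $U_*\ge C^{-M}e^{-\Phi}$ on each $D_x$, outside a subset of measure $\eps\tau(x)^{-d}$, if $\delta$ is small.

Choose the coefficients $\gamma$ independently and uniformly in $[1,2]$. Conditioning on all but the coefficient of the largest term, we see that $|U(x)|<\tau^{-2d}U_*(x)$ has probability at most $2\tau^{-2d}$. So the expected integral of $\tau^d$ over the set of such $x$ is at most $2\int_\Omega\tau^{-d}\le\eps$. Fix coefficients for which this integral is at most $\eps$. Since $\tau^{-2d}C^{-M}>N^{-N^{20}/4}$, we get $|\cB_2\cap D_x|\le C\eps\tau(x)^{-d}$.

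Now fix $\eps$, depending only on $d$, so that $\cB=\cB_1\cup\cB_2$ satisfies \eqref{eq:thin}. This also fixes $c_1$.

\emph{Step 4: an exact solution.} Let $v$ be given by Lemma~\ref{lem:abs} and put $u=U+v$. Then $\cP u=0$ on $\cB$ and $|\cP u|\le C\tau^2E$. Off $\cB$, inequality \eqref{eq:om} gives
\[
 \frac E{|U|}\le N^{-N^{20}/4}+C\sum_g\omega(x_g)1_{Z_g}=o(1),
\]
so $|u|\ge|U|/2>0$ there. In particular $u\not\equiv0$. Dividing $\cP u$ by $u$ off $\cB$, we obtain
\begin{equation}\label{eq:ex}
 \cP u=\Bigl(V_1+\sum_gV_g\Bigr)u,\qquad |V_1|\le1,\qquad |V_g|\le C\tau^2\omega(x_g)1_{Z_g},
\end{equation}
with real $V_1$ and $V_g$.

Near $\partial\Omega$ we have $\Phi\ge e^N/(CN^2)$ and $|u|+|\Delta u|\le e^{-\Phi+3MN}$. So $u$ and $\Delta u$ vanish there faster than any power of the distance to $\partial\Omega$. Extend $u$, $V_0$ and $V_1$ by zero. A cutoff argument shows that \eqref{eq:ex} holds in $\R^d$, with $\Delta u$ bounded. Hence $u\in C^1(\R^d)$.

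\emph{Step 5: changing the potential on the nodal set.} The potentials $V_g$ are too large. However, adding a measure on $\{u=0\}$ to the potential does not affect the equation, and we use this freedom in dual form.

On $3Z_g$ we have $|v|\le CE=o(\kappa_gm(x_g))$, so \eqref{eq:near} holds for $u$ as well. Let $D$ be a ball of radius $R_0/\tau(z)$ centred in $Z_g$. By Lemma~\ref{lem:low}, each of the sets $\{\pm u>0\}$ occupies a fixed fraction of $D$. For a real $\varphi\in C_0^\infty(\R^d)$, the functions $u\varphi1_{\{\pm u>0\}}$ are Lipschitz, and each vanishes on one of these sets. Poincar\'e's inequality gives
\[
 \int_D|u\varphi|\le C\tau^{-1}\int_D|\nabla(u\varphi)| .
\]
Summing over a cover of $Z_g$ with bounded overlap, we get
\[
 \Bigl|\int V_gu\varphi\Bigr|\le C\int_{2Z_g}\tau\,\omega(x_g)\,|\nabla(u\varphi)| .
\]
By the Hahn--Banach theorem there is a real vector field $W_g$ such that, for all $\varphi$,
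\begin{equation}\label{eq:W}
 \int V_gu\varphi=\int W_g\cdot\nabla(u\varphi),\qquad |W_g|\le C\tau\,\omega(x_g)1_{2Z_g}.
\end{equation}
Put $W=\sum_gW_g$.

\emph{Step 6: the form bound.} Let $W'$ be the sum of those $W_g$ whose centre has $N(z)\ge N_1$. We claim that
\begin{equation}\label{eq:kato}
 \cN*|W'|^2\le CN_1^{-3/10}.
\end{equation}
By \eqref{eq:omK} and scaling, $\cN*|W_g|^2\le CN^{-3/10}$ and $\int|W_g|^2\le CN^d\tau^{2-d}$. Fix a point $x$. At most one centre satisfies $|x-z|<\ell(z)/4$. Its two poles nearest to $x$ contribute at most $CN^{-3/10}$. Its other poles contribute at most $C\sum_{j\ge1}N^d(jL)^{2-d}\le CN^{-1}$.

For every other centre, spread the total mass of its poles uniformly over $D(z,\ell(z)/8)$. This changes the potential at $x$ by a bounded factor. These balls are disjoint, and the resulting density is at most
\begin{equation}\label{eq:dens}
 CMN^d\tau^{2-d}\ell^{-d}\le CN^{20-7d}\tau^{2-d/2}\le CN^{-8},
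\end{equation}
because $d\ge4$. As $\Omega$ is bounded, \eqref{eq:kato} follows.

The field $W-W'$ is bounded. So \eqref{eq:kato} shows that $|W|^2$ belongs to the Kato class, and in particular $W\in L_2$. Schur's test gives $\|W'f\|^2\le CN_1^{-3/10}\|\nabla f\|^2$. Since
\[
 |\langle\dv W,|f|^2\rangle|\le2\|Wf\|\,\|\nabla f\|
\]
and $N_1$ is arbitrary, $q_0=V_0-V_1+\dv W$ has relative bound zero.

By \eqref{eq:ex} and \eqref{eq:W},
\[
 \int\nabla u\cdot\nabla\varphi+\int(V_0-V_1)u\varphi-\int W\cdot\nabla(u\varphi)=0,\qquad\varphi\in C_0^\infty(\R^d).
\]
Thus $u$ lies in the kernel of the form sum $-\Delta+q_0$. Both $u$ and $q_0$ are supported in $\overline\Omega\subset D(0,3/2)$. Let $q$ be the sum of the translates of $q_0$ by $4\Z^d$. Their supports are separated, so $q$ still has relative bound zero. All translates of $u$ by $4\Z^d$ are eigenfunctions of $-\Delta+q$ with eigenvalue $0$. A dilation makes the period lattice $\Z^d$.
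\end{proof}

\begin{remark}
Theorem~\ref{thm:ev} also shows that weak unique continuation fails for distributional potentials of relative bound zero when $d\ge4$. The construction does not reach $d=3$. There the density in \eqref{eq:dens} contains the unbounded factor $\tau^{1/2}$, and the wave packet in $P$ has no room for its thin direction.
\end{remark}

\end{document}
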